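\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\be}{\mathbf e}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}

\title[Supercritical Hamiltonian systems in a ball]{Solutions in a ball for Hamiltonian elliptic systems with arbitrary supercritical growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J57; 35B25; 35B33; 35B53.}
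\keywords{Hamiltonian elliptic system; Pohozaev identity; Half-space; Sign-changing solutions; Concentration on spheres.}

\begin{document}
\begin{abstract}
We consider the Dirichlet problem for
$$
-\varepsilon^2\Delta u+u=|v|^{q-2}v,\qquad -\varepsilon^2\Delta v+v=|u|^{p-2}u
$$
in a ball of $\R^N$, $N\geq3$. On and above the critical hyperbola, the Pohozaev identity excludes positive solutions, and it excludes all nontrivial solutions if $p=q$. We prove that nontrivial solutions exist for all $p,q>2$ with $p\neq q$, however large, and all small $\varepsilon$. They change sign and concentrate on a sphere in the boundary, and their number tends to infinity as $\varepsilon\to0$. The same holds in every smooth bounded domain of revolution. The main step is to show that the Esteban--Lions theorem fails for systems: for subcritical exponents, the limit problem in a half-space has a nontrivial finite energy solution if and only if $p\neq q$. This solution is obtained from a network of spikes whose two components have different asymptotic nodal directions.
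\end{abstract}
\maketitle

\section{Introduction and main results}

This paper deals with the Hamiltonian system
\begin{equation}\label{P}
\begin{cases}
-\varepsilon^2\Delta u+u=|v|^{q-2}v&\text{in }\Omega,\\
-\varepsilon^2\Delta v+v=|u|^{p-2}u&\text{in }\Omega,\\
u=v=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^N$ is a smooth bounded domain, $N\geq3$, $p,q>2$ and $\varepsilon>0$. No sign is imposed on $u$ and $v$. We ask whether the shape of $\Omega$ really obstructs existence in the critical and supercritical range
\begin{equation}\label{super}
\frac1p+\frac1q\leq\frac{N-2}N.
\end{equation}

For the single equation $-\varepsilon^2\Delta u+u=|u|^{p-2}u$ the answer is classical. If $p\geq2N/(N-2)$ and $\Omega$ is star-shaped, the only solution is zero, by the identity of Pohozaev \cite{Po}. A related identity led Esteban and Lions \cite{EL} to prove that there is no nontrivial finite energy solution in a half-space. Neither result requires positivity. Both reflect the fact that a Dirichlet boundary repels a concentrated solution, which also governs the location of spikes \cite{NW}. In an annulus, the repulsion of the inner boundary can stop a sphere from shrinking. This gives solutions concentrating on spheres, also for supercritical $p$; see \cite{AMN,RS,PS}.

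For \eqref{P}, the identity of Mitidieri \cite{Mi} and van der Vorst \cite{vdV} reads
\begin{equation}\label{poho}
\Bigl(\frac Np+\frac Nq-N+2\Bigr)\int_\Omega|u|^p-2\int_\Omega uv
=\varepsilon^2\int_{\partial\Omega}\partial_\nu u\,\partial_\nu v\;x\cdot\nu .
\end{equation}
Under \eqref{super}, it excludes positive solutions in star-shaped domains. For other solutions it is inconclusive, since $\partial_\nu u\,\partial_\nu v$ has no sign. The same difficulty is familiar for polyharmonic equations with Navier conditions; see \cite{GGS,LS}. Sign-changing solutions of Hamiltonian systems have been found in bounded domains below the critical hyperbola \cite{BMRT}, and in $\R^N$ for the critical Lane--Emden system \cite{CS,GKPY}.

Our starting point is the work of Zhang, Zhang and Zhong \cite{ZZZ}. For an annulus in $\R^{2m}$ and $2<p,q<2(m+1)/(m-1)$, they construct positive solutions of \eqref{P} that concentrate on an $(m-1)$-sphere of the inner boundary. As they explain, the cases $m=2,4,8$ had been treated by Manna, Kannoth and Ruf. The hole is used to get around \eqref{poho}, and a half-space nonexistence lemma for positive pairs keeps the peaks at distance much larger than $\varepsilon$ from the boundary.

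We show that, when $p\neq q$, both obstructions disappear together with the sign condition. Let $1\leq k\leq N-2$ and $n=N-k$, and assume
\begin{equation}\label{sub}
p,q>2,\qquad\frac1p+\frac1q>\frac{n-2}n.
\end{equation}
The second inequality always holds if $k=N-2$. Write $x=(x',x_{k+2},x'')\in\R^{k+1}\times\R\times\R^{n-2}$. We call $\Omega$ \emph{$k$-symmetric} if it is invariant under $O(k+1)\times O(n-2)$ and meets $\{x''=0\}$. Balls and annuli centered at the origin are $k$-symmetric for every $k$. The $(N-2)$-symmetric domains are the domains of revolution about the $x_N$-axis.

\begin{theorem}\label{main}
Let $\Omega$ be a smooth bounded $k$-symmetric domain. Assume \eqref{sub} and $p\neq q$. For every $j\in\mathbb N$ there are $\varepsilon_0,c,C>0$ such that, for all $0<\varepsilon<\varepsilon_0$, problem \eqref{P} has $j$ classical solutions with distinct energies and with the following properties. Each component takes values above $c$ and below $-c$, and for each solution there is a $k$-dimensional sphere $\Gamma_\varepsilon\subset\partial\Omega$ such that
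\begin{equation}\label{decay}
|u_\varepsilon(x)|+|v_\varepsilon(x)|\leq C\exp\bigl(-c\operatorname{dist}(x,\Gamma_\varepsilon)/\varepsilon\bigr).
\end{equation}
If $\Omega$ is a ball or an annulus, $\Gamma_\varepsilon$ converges to a great $k$-sphere of the outer boundary.
\end{theorem}

The choice $k=N-2$ decides solvability in the ball for small $\varepsilon$.

\begin{corollary}\label{ball}
Let $\Omega$ be a ball and let $p,q>2$ satisfy \eqref{super}. For all sufficiently small $\varepsilon$, problem \eqref{P} has a nontrivial classical solution if and only if $p\neq q$.
\end{corollary}

The profiles of these solutions are provided by our second theorem.

\begin{theorem}\label{half}
Let $n\geq2$ and assume \eqref{sub}. The problem
\begin{equation}\label{H}
-\Delta u+u=|v|^{q-2}v,\qquad-\Delta v+v=|u|^{p-2}u,\qquad u,v\in H^1_0(\R^n_+)\cap L^\infty(\R^n_+),
\end{equation}
has a nontrivial solution if and only if $p\neq q$. In that case it has exponentially decaying classical solutions of arbitrarily large energy.
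\end{theorem}

\begin{remark}
For $N=2m$ and $k=m-1$, Theorem \ref{main} gives spheres of the dimension considered in \cite{ZZZ}, but no hole is needed. We know of no earlier published example of a nontrivial solution of \eqref{P} in a star-shaped domain under \eqref{super}, or of \eqref{H}. The proof uses both the mass terms and the symmetry of $\Omega$. It does not cover the Lane--Emden system or arbitrary domains.
\end{remark}

Let us describe the method. A decaying solution in $\R^n$ has far fields $u\sim\alpha\,a(\theta)G(r)$ and $v\sim\beta\,b(\theta)G(r)$, where $G$ is the fundamental solution of $-\Delta+1$ and $\alpha,\beta>0$. A Dirichlet wall with normal $\theta$ at a large distance $d$ pushes it away with a force proportional to an average of $ab$ over an angle of order $d^{-1/2}$. If $p=q$, then $a=b$ and the wall always repels. If $a$ and $b$ change sign at different angles, a very distant wall attracts the solution and a nearer one repels it. An equilibrium lies in between.

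We therefore need a nondegenerate entire solution of this kind. We build it from many ground states of both signs, placed along a balanced planar network whose convex hull has two adjacent corners of opposite signs. To leading order, $a$ and $b$ vanish in the same direction, normal to the side joining these corners. The central point is to prove that the next order separates the two zeros for \emph{every} pair $p\neq q$.

Gluing spikes along balanced networks is due, for the scalar equation, to Musso, Pacard and Wei \cite{MPW} and Ao, Musso, Pacard and Wei \cite{AMPW}, following ideas of Kapouleas for surfaces of constant mean curvature. Nondegeneracy of the solutions of \cite{MPW} was studied by Ao, Musso and Wei \cite{AMW}. Our network is the double polygon of \cite{MPW} with one side modified. We also use the nondegeneracy of the ground state of the system, recalled in Lemma \ref{ground}.

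Section \ref{s2} describes the network, and Section \ref{s3} constructs the entire solution. The zeros of $a$ and $b$ are separated in Section \ref{s4}. Theorem \ref{half} is proved in Section \ref{s5}, and Theorem \ref{main} in Section \ref{s6}.

\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item Exchanging the components if necessary, we take $q<p$. We set $s=q-2$ and $\sigma=\min\{s,1\}$.
\item We write $f(t)=|t|^{p-2}t$ and $g(t)=|t|^{q-2}t$. For $z=(u,v)$, we put $F(z)=(g(v),f(u))$, $S(z)=(-\Delta+1)z-F(z)$ and $L_z=-\Delta+1-F'(z)$.
\item We use the pairing $\langle z,\tilde z\rangle=\int(u\tilde v+v\tilde u)$, for which $L_z$ is symmetric.
\item The plane $\R^2$ is identified with $\R^2\times\{0\}\subset\R^n$. All pairs of functions on $\R^n$ are invariant under $O(n-2)$ acting on the last $n-2$ variables.
\item The constants $C$ (large) and $c,\gamma$ (small) are positive and may vary. Up to the end of Section \ref{s5} they do not depend on the large parameter $\ell$, and $o(1)$ refers to $\ell\to\infty$.
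\end{itemize}

\section{A balanced network}\label{s2}

For a planar graph with straight edges, let $\bx$ be the list of its vertices and $L_e(\bx)$ the length of the edge $e$. Weights $w_e\in\R$ are \emph{balanced} if $\sum w_e\nabla L_e=0$. This means that at each vertex the weighted sum of the outgoing unit vectors is zero. A \emph{flex} is a displacement $\zeta$ of the vertices with $\nabla L_e\cdot\zeta=0$ for all $e$. It rotates each edge at some rate $\varpi_e$. On flexes, the Hessian of $\sum w_eL_e$ is
$$
\cQ(\zeta)=\sum_ew_eL_e\varpi_e^2 .
$$
For balanced weights, $\sum w_eL_e=0$, and infinitesimal rigid motions belong to the kernel of this Hessian.

Let $\eta\in(0,1)$ be a small number, which will be fixed in Section \ref{s4}. Take the regular heptagon $R_1\dots R_7$ in the lower half-plane with $R_1=(-5-\eta,0)$ and $R_2=(95-\eta,0)$. Let $R_j'$ be the midpoint between $R_j$ and the center. Give the weight $-1$ to the sides $R_jR_{j+1}$, the weight $1$ to the sides $R'_jR'_{j+1}$, and the weight $2\sin(\pi/7)$ to the spokes $R_jR_j'$.

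Next introduce the points
$$
A=(-5,0),\qquad P_\pm=(-3,\pm2),\qquad B=(-2,0),
$$
and their mirror images $A',P_\pm',B'$ in the vertical axis. Replace the side $R_1R_2$ by the following thirteen edges:
$$
\begin{array}{c|ccccc}
e&R_1A,\ A'R_2&AP_\pm,\ A'P'_\pm&P_\pm P'_\pm&P_\pm B,\ P'_\pm B'&BB'\\ \hline
w_e&-1&-1/\sqrt2&-3/4&\sqrt5/4&1/2
\end{array}
$$
We call the last eleven of them the \emph{lens}. One checks directly that the resulting network is embedded and balanced. Exactly three edges meet at each vertex. No two of them are parallel, and the smallest angle is $\arctan2>\pi/3$. As the graph is connected, all balanced weights are multiples of $w$. Moreover,
\begin{equation}\label{Sigma}
\Sigma:=\sum_ew_eL_e\log|w_e|
=350\log\Bigl(2\sin\frac\pi7\Bigr)+2\log2+9\log\frac43+5\log\frac{\sqrt5}4<0,
\end{equation}
because $2\sin(\pi/7)<0.9$.

\begin{lemma}\label{flex}
The kernel of the form $\cQ$ on the space of flexes consists of the infinitesimal rigid motions.
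\end{lemma}
\begin{proof}
The lens is balanced if we add the segment $TT'=AA'$ with weight $1$. The same holds for the thirteen new edges with $TT'=R_1R_2$. Pair the balancing condition with a flex $\zeta$, with $\bx$, and with $\zeta$ rotated by $\pi/2$. In both cases we find that $\zeta$ preserves $|TT'|$ to first order and that, summing over the edges in question,
\begin{equation}\label{terminal}
\sum w_eL_e=-|TT'|,\qquad\sum w_eL_e\varpi_e=-|TT'|\,\varpi_{TT'}.
\end{equation}
Hence every flex splits uniquely as $\zeta^1+\zeta^2+\zeta^3$, where:
\begin{itemize}
\item $\zeta^1$ is a flex of the double heptagon that carries the lens rigidly with $R_1R_2$;
\item $\zeta^2$ fixes the heptagons and moves the lens rigidly, with $A,A'$ moving vertically;
\item $\zeta^3$ moves only $P_\pm,P'_\pm,B,B'$.
\end{itemize}
By \eqref{terminal}, the three classes are $\cQ$-orthogonal, and $\cQ(\zeta^1)$ can be computed on the double heptagon.

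For $\zeta^1$, let $\varpi_j$ and $\varpi'_j$ be the rates of the outer and inner sides. The $j$th trapezoid remains closed only if both its spokes rotate at the rate $2\varpi_j-\varpi_j'$. After subtracting a rotation, all spokes therefore have rate zero and $\varpi_j'=2\varpi_j$. Thus $\cQ(\zeta^1)=100\sum\varpi_j^2$, which vanishes only for rigid motions.

For $\zeta^2$, the form $-\cQ$ is the sum of $L\varpi^2$ over the segments $R_1A$, $AA'$ and $A'R_2$. It is positive definite.

Finally, the flexes $\zeta^3$ are given, for $\mu_\pm\in\R$, by
$$
\zeta_{P_\pm}=\mu_\pm(1,\mp1),\quad\zeta_{P'_\pm}=\mu_\pm(1,\pm1),\quad
\zeta_B=(b_1,b_2),\quad\zeta_{B'}=(b_1,-b_2),
$$
with $b_1=\frac32(\mu_++\mu_-)$ and $b_2=\frac34(\mu_--\mu_+)$. The ratios $w_e/L_e$ in the last four columns of the table are $-\frac14,-\frac18,\frac14,\frac18$. Consequently
\begin{align*}
\cQ(\zeta^3)&=-\tfrac32(\mu_+^2+\mu_-^2)+\tfrac5{32}\bigl[(\mu_++3\mu_-)^2+(3\mu_++\mu_-)^2\bigr]+\tfrac9{32}(\mu_+-\mu_-)^2\\
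&=\tfrac1{32}\bigl(11\mu_+^2+42\mu_+\mu_-+11\mu_-^2\bigr),
\end{align*}
which is nondegenerate.
\end{proof}

Put $P=P_+$ and $R=R_1$, and let $\theta_\eta$ be the unit vector in the direction $(-2,2+\eta)$. The function $y\mapsto y\cdot\theta_\eta$ attains its maximum over the network exactly at $P$ and $R$. The six edges leaving $P$ and $R$ have five distinct directions, with polar angles
\begin{equation}\label{dirs}
\tfrac{5\pi}4,\ 2\pi-\arctan2,\ 2\pi\quad\text{at }P,\qquad
\tfrac{9\pi}7,\ \tfrac{23\pi}{14},\ 2\pi\quad\text{at }R.
\end{equation}
These directions $\be$ do not depend on $\eta$, and they satisfy $\be\cdot\theta_\eta<0$. Let $\be_*$ be the first one, which points from $P$ to $A$. It is the only one with $\be\cdot\theta_0=0$.

We now subdivide the edges. Give the sign $+1$ to the vertices of the heptagons and the sign $-1$ to those of the lens. Then every edge of positive weight joins vertices of equal sign. For a large integer $M$, choose integers $M_e=ML_e+O(1)$ such that $M_e$ is odd for $R_1A$ and $A'R_2$, is even for the other edges of negative weight, and
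\begin{equation}\label{Me}
1\leq\Sigma^{-1}\sum_ew_eM_e\leq C.
\end{equation}
Since $\sum w_eL_e=0$, condition \eqref{Me} is achieved by a bounded change of $M_e$ on one spoke.

Divide $e$ into $M_e$ parts. Let $i$ label the points so obtained, including the vertices, and write $i\sim j$ for consecutive points. Extend the signs to $\tau_i=\pm1$ so that $\tau_i\tau_j=\operatorname{sgn}w_e$ whenever $i\sim j$ on $e$. For positions $\by=(y_i)$ in $\R^2$, define
$$
\cE(\by)=-\sum_{i\sim j}\tau_i\tau_jG(y_i-y_j),
$$
where each pair is counted once and $G$ is the fundamental solution of $-\Delta+1$ in $\R^n$. To remove rigid motions, we put $R_1$ at the origin and $R_2$ on the horizontal axis. These three coordinates are called \emph{pinned}, and the others \emph{free}.

\begin{lemma}\label{discrete}
For large $M$ there are $\ell\asymp M$ and a critical point $\by^*$ of $\cE$ with the following properties. Up to a translation, the vertices are $M\ell(\bx+o(1))$. The points on $e$ are aligned and equally spaced, at distance $\ell-\log|w_e|+o(1)$. Nonconsecutive points are at distance at least $1.04\,\ell$. The Hessian $\cE''(\by^*)$ in the free coordinates has an inverse of norm at most $\ell^Ce^\ell$.
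\end{lemma}
\begin{proof}
Let $\Psi(r)=-G'(r)$. Then $\log\Psi(r)=-r-\frac{n-1}2\log r+\mathrm{const}+O(1/r)$, and this expansion may be differentiated. For $w\neq0$ and small $t>0$, define $\chi(t,w)$ by $\Psi(\chi/t)=|w|\Psi(1/t)$. By the expansion, $\chi$ has a $C^1$ extension across $t=0$, with $\chi(0,w)=1$ and $\partial_t\chi(0,w)=-\log|w|$.

Let $e_0$ be a side of the inner heptagon. With gradients taken in the free coordinates of the vertices, consider the square system
\begin{equation}\label{IFT}
\sum_e\tilde w_e\nabla L_e(\tilde\bx)=0,\qquad
L_e(\tilde\bx)=\nu_e\,\chi(t,\tilde w_e),\qquad\tilde w_{e_0}=1
\end{equation}
for $(\tilde\bx,\tilde w,t)$. For the parameters $\nu_e=L_e(\bx)$, it has the solution $(\bx,w,0)$.

Let $(\zeta,\dot w,\dot t)$ be in the kernel of the linearization. Then $\nabla L_e\cdot\zeta=-\dot tL_e\log|w_e|$. Multiplying by $w_e$ and summing gives $\Sigma\dot t=0$. Thus $\dot t=0$ and $\zeta$ is a flex. Testing the first equation with flexes, we get $\zeta=0$ from Lemma \ref{flex}. Then $\dot w$ is balanced and $\dot w_{e_0}=0$, so $\dot w=0$.

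The implicit function theorem now solves \eqref{IFT} for $\nu_e=M_e/M$. The same summation gives $t=(M\Sigma)^{-1}\sum w_eM_e+o(1/M)$. By \eqref{Me}, $\ell:=1/t\asymp M$. Place the vertices at $M\ell\tilde\bx$ and subdivide the edges equally. The spacing on $e$ is $\ell_e=\ell\chi(t,\tilde w_e)$, and $\tau_i\tau_j\Psi(\ell_e)=\tilde w_e\Psi(\ell)$. Hence the derivatives of $\cE$ in the free coordinates vanish. So do the other three, by Euclidean invariance. The bound on the distances follows from $2\sin(\frac12\arctan2)>1.05$.

To estimate the inverse, split a displacement as $\zeta'+\zeta''$, where $\zeta'$ is affine along each edge and $\zeta''$ vanishes at the vertices. All terms of $\cE$ on one edge have the same $2\times2$ Hessian, whose inverse is $O(\ell/\Psi(\ell))$. The splitting is therefore $\cE''$-orthogonal. On $\zeta''$ the Hessian acts as this matrix times the discrete Dirichlet Laplacian, which gives the required bound on that subspace.

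On equally spaced configurations, define $(\tilde\bx,\tilde w,t)$ as functions of the vertices by $\ell=\ell_{e_0}$ and the formulas above. The last two equations of \eqref{IFT} then hold identically, and the gradient of $\cE$ is $\Psi(\ell)\sum\tilde w_e\nabla L_e(\tilde\bx)$. Differentiate at $\by^*$ in the direction $\zeta'$. The linearization of \eqref{IFT} has a uniformly bounded inverse, so the variation of $(\tilde\bx,\tilde w,t)$ is at most $C/\Psi(\ell)$ times the variation of the gradient. Since the vertices are $M\tilde\bx/t$, this bounds $\zeta'$.
\end{proof}

\section{An entire solution and its nondegeneracy}\label{s3}

We use the following result of Guo and Pu \cite[Theorem 1.1 and Lemma 2.2]{GP}. As explained there, uniqueness and nondegeneracy for $p,q>2$ are due to Cassani and Romani.

\begin{lemma}\label{ground}
Under \eqref{sub}, the equation $S(W)=0$ has a positive, radial, strictly decreasing solution $W=(U,V)$ in $\R^n$, which is $O(e^{-\varkappa|y|})$ for every $\varkappa<1$. The bounded solutions of $L_W\phi=0$ are the linear combinations of $\partial_1W,\dots,\partial_nW$.
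\end{lemma}

Only $\partial_1W$ and $\partial_2W$ remain in our symmetry class. Put
$$
c_0=\langle\partial_1W,\partial_1W\rangle>0,\qquad
\kappa=(\alpha,\beta)=\int F(W)e^{y\cdot\theta}\,dy\quad(|\theta|=1).
$$
The mean value property for $-\Delta+1$, applied to $W=G*F(W)$, gives
\begin{equation}\label{tail}
\begin{split}
W(y)&=\kappa\,G(y)+O(e^{-(1+\gamma)|y|}),\\
\langle W(\cdot-y),F(W)\rangle&=2\bigl(G*f(U)*g(V)\bigr)(y)=2\alpha\beta\,G(y)+O(e^{-(1+\gamma)|y|})
\end{split}
\end{equation}
as $|y|\to\infty$, together with two derivatives. In particular, $|W|\leq Ce^{-|y|}$, $|\nabla U|\leq CU$ and $|\nabla V|\leq CV$.

Let $|\by-\by^*|\leq1/\ell$. There are $O(\ell)$ points, and they form a set of diameter $O(\ell^2)$. Set
$$
W_i=\tau_iW(\cdot-y_i),\qquad z_0=\sum_iW_i,\qquad E=F(z_0)-\sum_iF(W_i)=-S(z_0).
$$
For $\mu=(i,l)$ with $l\in\{1,2\}$, put $Z_\mu=\partial_lW_i$. Let $\cI$ be the set of the three pinned indices $\mu$. Write $r_i=|y-y_i|$, and let $d_1\leq d_2$ be the two smallest of the $r_i$. Then $d_1+d_2\geq\ell-C$.

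For $a,b\geq0$, let $\mathfrak h(a,b)=\max\{a,b\}^s\min\{a,b\}$. On bounded sets, $g'$ is H\"older continuous with exponent $\sigma$, and
\begin{equation}\label{elem}
|g(a+b)-g(a)-g(b)|+|a|\,|g'(a+b)-g'(a)|\leq C\mathfrak h(|a|,|b|).
\end{equation}
The same holds for $f$, even with $p-2$ in place of $s$. Put
$$
H_{ij}=\mathfrak h(e^{-r_i},e^{-r_j})\leq e^{-(1+\sigma)(r_i+r_j)/2},\qquad\varrho=e^{-(1/2+\sigma/4)\ell}.
$$
Adding the spikes one at a time, we obtain
\begin{equation}\label{E}
|E|\leq\ell^C\max_{i\neq j}H_{ij}=\ell^Ce^{-sd_1-d_2}\leq\varrho.
\end{equation}

Fix a small $\delta>0$. A weight $\omega>0$ is called \emph{admissible} if $\log\omega$ has Lipschitz constant at most $1-\delta$. We write $\|h\|_\omega=\|h/\omega\|_\infty$.

\begin{lemma}\label{linear}
Let $\ell$ be large, let $\omega$ be admissible, and let $\cB$ be a matrix function with $\|\cB-F'(z_0)\|_\infty=o(1)$. If $\|h\|_\omega<\infty$, the problem
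$$
(-\Delta+1-\cB)\phi=h+\sum_\mu c_\mu Z_\mu,\qquad\langle\phi,Z_\mu\rangle=0\quad\text{for all }\mu,
$$
has a unique solution $(\phi,c)$ with $\|\phi\|_\omega<\infty$. It satisfies $\|\phi\|_\omega+\max|c_{(i,l)}|/\omega(y_i)\leq C\|h\|_\omega$, with $C$ independent of $\omega$.
\end{lemma}
\begin{proof}
By a Neumann series we may take $\cB=F'(z_0)$. By the Fredholm alternative it is enough to prove the estimate. Pair the equation with $Z_\mu$, $\mu=(i,l)$. The diagonal blocks of the matrix $\langle Z_\mu,Z_{\mu'}\rangle$ equal $c_0\mathrm{Id}$, and the other blocks are $O(e^{-(1-\delta/2)|y_i-y_j|})$. Also $L_{z_0}Z_\mu=(F'(W_i)-F'(z_0))Z_\mu$, so $\int|L_{z_0}Z_\mu|e^{(1-\delta)r_i}=o(1)$. Hence
$$
\max|c_{(i,l)}|/\omega(y_i)\leq C\|h\|_\omega+o(1)\|\phi\|_\omega.
$$

Suppose that $\|\phi\|_\omega=1$ and $\|h\|_\omega\to0$ along a sequence $\ell\to\infty$. Convolution with $G$ is uniformly bounded for these norms, and $F'(z_0)$ is small where $d_1$ is large. Thus $|\phi|\geq c\,\omega$ at a point within a fixed distance of some $y_i$. A subsequence of $\phi(y_i+\cdot)/\omega(y_i)$ converges locally uniformly to a nonzero solution of $\phi=G*(F'(W)\phi)$. This solution is $O(e^{(1-\delta)|y|})$ and is orthogonal to $\partial_1W$ and $\partial_2W$. Iterating the integral equation shows that it is bounded, which contradicts Lemma \ref{ground}.
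\end{proof}

The solution does not depend on the weight, because the maximum of two admissible weights is admissible.

\begin{proposition}\label{entire}
For large $M$ there are $\by=\by^*+O(e^{-\gamma\ell})$ and a solution $z=z_0+\phi$ of $S(z)=0$ in $\R^n$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\langle\phi,Z_\mu\rangle=0$ for all $\mu$, and $\|\phi\|_\omega\leq C\|E\|_\omega$ for every admissible $\omega$. In particular, $|\phi|\leq C\varrho$ and $|z_0|+|\phi|\leq Ce^{-(1-\delta)d_1}$.
\item[(ii)] For every bounded $h$, the problem
$$
L_z\psi=h+\sum_{\mu\in\cI}c_\mu Z_\mu,\qquad\langle\psi,Z_\mu\rangle=0\quad(\mu\in\cI),
$$
has a unique bounded solution, and $\|\psi\|_\infty+|c|\leq e^{2\ell}\|h\|_\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1: reduction.} Lemma \ref{linear} with $\omega=1$ and the contraction principle give a pair $\phi=O(\varrho)$, continuous in $\by$ and orthogonal to all $Z_\mu$, such that $z=z_0+\phi$ solves $S(z)=\sum c_\mu Z_\mu$. This is the equation of Lemma \ref{linear} with
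\begin{equation}\label{B}
h=E,\qquad\cB=\int_0^1F'(z_0+t\phi)\,dt.
\end{equation}
Hence (i) holds, and $\nabla\phi=O(\varrho)$ by elliptic estimates. For $0\leq t\leq1$, inequality \eqref{elem} bounds $(F'(z_0+t\phi)-F'(W_i))Z_{(i,l)}$ by $\ell^C\max_jH_{ij}+Ce^{-\sigma r_i}|\phi|$. Therefore
\begin{equation}\label{LZ}
\bigl\|(F'(z_0+t\phi)-F'(W_i))Z_{(i,l)}\bigr\|_{L^1\cap L^\infty}\leq C\varrho,
\end{equation}
and so $\langle S(z),Z_\mu\rangle=-\langle E,Z_\mu\rangle+O(\varrho^2)$.

In the last pairing we replace $E$ by $F'(W_i)\sum_{j\neq i}W_j$. Where $r_i=d_1$, the integrand changes by at most $\ell^Ce^{-d_1-(1+\sigma)d_2}$. Elsewhere $r_i\geq d_2$, and it changes by at most $\ell^C(e^{-\sigma d_1-2d_2}+e^{-d_1-(1+\sigma)d_2})$. The total error is $O(e^{-(1+\gamma)\ell})$. Moreover,
$$
\langle F'(W_i)W_j,Z_\mu\rangle=-\partial_{y_\mu}\langle W_j,F(W_i)\rangle,
$$
where $y_\mu$ is the $l$th coordinate of $y_i$. By \eqref{tail} and Lemma \ref{discrete}, nonconsecutive pairs are negligible, and we arrive at
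\begin{equation}\label{reduced}
c_0c_\mu=-2\alpha\beta\,\partial_{y_\mu}\cE(\by)+O(e^{-(1+\gamma)\ell}).
\end{equation}

\textit{Step 2: choice of the points.} The second and third derivatives of $\cE$ are $O(\ell^Ce^{-\ell})$. By Lemma \ref{discrete}, \eqref{reduced} and Brouwer's theorem, we can choose the free coordinates within $e^{-\gamma\ell/2}$ of $\by^*$ so that $c_\mu=0$ for $\mu\notin\cI$.

Let $X$ be one of the two unit translation fields of $\R^2$, or the unit rotation field about $R_1$. Since $z$ decays exponentially, $\langle S(z),X\cdot\nabla z\rangle=0$. On the other hand,
\begin{equation}\label{killing}
\langle Z_{(i,l)},X\cdot\nabla z\rangle=c_0X_l(y_i)+O(e^{-\gamma\ell}).
\end{equation}
For $(i,l)\in\cI$ and our three fields, this is a matrix with bounded inverse. Hence the remaining $c_\mu$ vanish.

\textit{Step 3: proof of (ii).} We claim that
\begin{equation}\label{hess}
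\langle L_zZ_\mu,Z_{\mu'}\rangle=2\alpha\beta\,\partial_{y_\mu}\partial_{y_{\mu'}}\cE(\by^*)+O(e^{-(1+\gamma)\ell}).
\end{equation}
Let $\mu$ and $\mu'$ belong to different points $y_i$ and $y_j$. We have $F'(z)=\sum_mF'(W_m)+O(e^{-\gamma\ell})$ uniformly. Also $\int e^{-r_i-r_j}\leq\ell^Ce^{-\ell}$, and $\int e^{-r_i-r_j-\sigma r_m}\leq e^{-(1+\gamma)\ell}$ for $m\neq i,j$. Up to the stated error, the left-hand side of \eqref{hess} is therefore
$$
-\langle F'(W_j)Z_\mu,Z_{\mu'}\rangle=-\partial_{y_\mu}\partial_{y_{\mu'}}\langle W_i,F(W_j)\rangle,
$$
and \eqref{tail} applies. For the diagonal blocks, $L_z\partial_lz=0$ and \eqref{LZ} give
$$
\sum_i\langle L_zZ_{(i,l)},Z_{\mu'}\rangle=-\langle\partial_l\phi,L_zZ_{\mu'}\rangle=O(\varrho^2).
$$
The corresponding sums for $\cE''$ vanish by translation invariance. This proves \eqref{hess}.

By the Fredholm alternative, only the estimate in (ii) has to be shown. Write $\psi=\sum\zeta_\mu Z_\mu+\psi^\perp$, with $\psi^\perp$ orthogonal to all $Z_\mu$. The three constraints give $|\zeta_\mu|\leq e^{-\gamma\ell}|\zeta|$ for $\mu\in\cI$. Lemma \ref{linear} and \eqref{LZ} give $\|\psi^\perp\|_\infty\leq C\|h\|_\infty+\ell^C\varrho|\zeta|$. Extend $c$ by zero and pair the equation with every $Z_\mu$. The result is
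$$
2\alpha\beta\,\cE''(\by^*)\zeta=c_0c+O\bigl(\ell^C\|h\|_\infty+e^{-(1+\gamma)\ell}|\zeta|+e^{-\gamma\ell}|c|\bigr).
$$
Thus $|c|\leq\ell^C(\|h\|_\infty+e^{-\ell}|\zeta|)$. The free rows and Lemma \ref{discrete} then yield $|\zeta|\leq\ell^Ce^\ell\|h\|_\infty$, and (ii) follows.
\end{proof}

\section{The far fields of the two components}\label{s4}

Let $z=(u,v)$ be the solution just obtained, translated so that $y_P=0$. By Proposition \ref{entire}(i),
\begin{equation}\label{source}
|F(z)|\leq Ce^{-(1+\gamma)d_1},\qquad
\Bigl|F(z)-\sum_iF(W_i)\Bigr|\leq e^{-\gamma\ell-(1+\gamma)d_1},\qquad
|z|\leq e^{C\ell^2-|y|}.
\end{equation}
The second bound follows by interpolation with the bound $C\varrho$, and the third from $z=G*F(z)$. For a unit vector $\theta\in\R^n$, define
$$
a(\theta)=\frac1\alpha\int g(v)e^{y\cdot\theta}\,dy,\qquad b(\theta)=\frac1\beta\int f(u)e^{y\cdot\theta}\,dy.
$$
When $\theta=\theta(t)=(\cos t,\sin t)$, we write $a(t)$ and $b(t)$.

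Let $D=|y_R|\asymp\ell^2$. Let $\theta_*=\theta(t_*)$ be the unit vector orthogonal to $y_R$ that tends to $\theta_\eta$. For $|t-t_*|\leq1/D$, the geometry of the network gives
\begin{equation}\label{height}
y_R\cdot\theta(t)=D\sin(t-t_*),\qquad y_i\cdot\theta(t)\leq-\gamma\ell\quad(i\neq P,R).
\end{equation}
Recall that $\tau_R=1$ and $\tau_P=-1$. By \eqref{source}, both $a$ and $b$ equal $e^{D\sin(t-t_*)}-1+O(e^{-\gamma\ell})$ in $C^1$ on this interval. So they have unique zeros $t_a$ and $t_b$ there, and
\begin{equation}\label{zeros}
t_a,t_b=t_*+O(e^{-\gamma\ell}),\qquad a'(t_a),\,b'(t_b)=D(1+o(1)).
\end{equation}
The following proposition is the only place where $p\neq q$ is needed.

\begin{proposition}\label{split}
For a suitable $\eta>0$, depending only on $n,p,q$, we have $|t_a-t_b|\geq e^{-3\ell}$ for all large $M$.
\end{proposition}

It is enough to prove that $|a-b|\geq e^{-2\ell}$ at $\theta=\theta(t_a)$. Put $\Lambda(h_1,h_2)=h_1/\alpha-h_2/\beta$. Since $\int\Lambda F(W_i)e^{y\cdot\theta}=0$, we have, with $\cB$ as in \eqref{B},
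\begin{equation}\label{ab}
a-b=\int\Lambda(E+\cB\phi)\,e^{y\cdot\theta}\,dy,\qquad|\cB|\leq Ce^{-s(1-\delta)d_1}.
\end{equation}

For unit vectors $\theta$ and $\be$ in $\R^2$, define the continuous function
$$
\Upsilon(\theta,\be)=\max_{|y|\leq|y-\be|}\bigl(y\cdot\theta-s|y|-|y-\be|\bigr).
$$
The maximum over $\R^n$ is attained in $\R^2$. Let $\be_{ij}$ be the direction of $y_j-y_i$. The function $H_{ij}$ is even with respect to the bisecting hyperplane of $y_i$ and $y_j$. Hence
\begin{equation}\label{pair}
\sup H_{ij}e^{y\cdot\theta}=\exp\bigl(y_i\cdot\theta+|y_j-y_i|\,\Upsilon(\theta,\be_{ij})\bigr)\qquad\text{if }\be_{ij}\cdot\theta\leq0.
\end{equation}
The region $|y|\geq\ell^3$ contributes $O(e^{-\ell^2})$ to $\int H_{ij}e^{y\cdot\theta}$. Up to this error, the integral is at most $\ell^C$ times the supremum.

We distinguish two cases. In the first, the main part of \eqref{ab} comes from the spikes at $P$ and $R$. In the second, it comes from a region far from all spikes.

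\subsection{The case $s\geq\sqrt2$}
Since $s>1$, Lemma \ref{ground} gives a unique bounded $\Phi_\be$, orthogonal to $\partial_1W$ and $\partial_2W$, such that
$$
L_W\Phi_\be-F'(W)\kappa\,e^{y\cdot\be}\in\operatorname{span}\{\partial_1W,\partial_2W\}.
$$
For $|\theta+\be|<s$, set
$$
\mathcal S(\theta,\be)=\int\Lambda\Bigl[F'(W)\bigl(\kappa\,e^{y\cdot\be}+\Phi_\be\bigr)\Bigr]e^{y\cdot\theta}\,dy,\qquad
\mathfrak M(\theta)=\sum_\be m_\be\,\mathcal S(\theta,\be).
$$
The sum is over the five directions in \eqref{dirs}. The coefficient $m_\be$ is the sum of $\tau_iw_e$ over the edges $e$ that leave $i\in\{P,R\}$ in the direction $\be$. All five coefficients are nonzero; for the repeated direction, $m_\be=-1+\frac34$. Note that $\mathfrak M$ does not depend on $\eta$, and that $|\theta_\eta+\be|<\sqrt2\leq s$.

\begin{lemma}\label{nonzero}
We have $\mathfrak M(\theta_\eta)\neq0$ for some arbitrarily small $\eta>0$.
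\end{lemma}
\begin{proof}
The function $\mathfrak M$ is real analytic on the component of $\{\theta:\max_\be|\theta+\be|<s\}$ that contains the vectors $\theta_\eta$. We show that it is not identically zero there.

Suppose that $s\leq2$. Rotate $\theta$ counterclockwise from $\theta_\eta$ until $|\theta+\be_*|$ reaches $s$. By \eqref{dirs}, the other four directions still satisfy $|\theta+\be|<s$ at that moment. Since $\Phi_\be$ is bounded and $p-2>s>1$, every term of $\mathfrak M$ is smooth up to this endpoint, with one exception. The exception is a nonzero multiple of $\Gamma(|\theta+\be_*|)$, where
$$
\Gamma(r)=\int g'(V)e^{ry\cdot\be_*}\,dy.
$$
By \eqref{tail} and monotone convergence, $\Gamma^{(j)}(r)\to\infty$ as $r\uparrow s$ exactly when
$$
\int_1^\infty\rho^{\,j-(s-1)(n-1)/2}\,d\rho=\infty.
$$
This holds for large $j$. If $s<2$, then $r=|\theta+\be_*|$ is a smooth local coordinate at the endpoint, and so $\mathfrak M\not\equiv0$. If $s=2$, then $p>q=4$, and \eqref{sub} forces $n\leq3$. In that case $\Gamma$ itself is unbounded, and again $\mathfrak M\not\equiv0$.

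Suppose now that $s>2$. Then $\mathcal S$ is defined for all $\theta$ and $\be$, and depends only on the angle between them. Let $(\rho,\vartheta)$ be polar coordinates in the first two variables, and let $\vartheta_\be$ be the polar angle of $\be$. In terms of modified Bessel functions, $e^{y\cdot\be}=\sum_mI_m(\rho)e^{im(\vartheta-\vartheta_\be)}$. For $m\geq2$, the $m$th Fourier coefficient of $\mathcal S$ is
$$
\mathcal S_m=\int\Lambda\bigl[F'(W)(\kappa I_m+\Phi_m)\bigr]I_m\,dy,\qquad
\Phi_m=\mathcal G_m\bigl[F'(W)(\kappa I_m+\Phi_m)\bigr].
$$
Here $\mathcal G_m$ is the inverse of $-\Delta+1$ on the mode $e^{im\vartheta}$. It preserves positivity, and on functions of $\rho$ alone it has the kernel $I_m(\min\{\rho,\rho'\})K_m(\max\{\rho,\rho'\})\rho'$.

We have $I_mK_m\leq1/(2m)$, the function $I_m$ is increasing, and $|F'(W)|\leq Ce^{-s\rho}$. Hence $\mathcal G_mF'(W)$ has norm $O(1/m)$ for the norm $\|\cdot/I_m\|_\infty$. For large $m$, the Neumann series gives a solution that is $O(I_m/m)$. It is bounded, so it equals $\Phi_m$ by Lemma \ref{ground}. Therefore
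$$
\mathcal S_m=\bigl(1+O(1/m)\bigr)\frac\beta\alpha\int g'(V)I_m^2-\bigl(1+O(1/m)\bigr)\frac\alpha\beta\int f'(U)I_m^2.
$$
Since $I_m(\rho)/\rho^m$ is increasing, the normalized measures $g'(V)I_m^2\,dy$ leave every compact set as $m\to\infty$. At infinity $f'(U)/g'(V)\to0$, because $p>q$. Thus $\mathcal S_m>0$ for all large $m$. The Fourier coefficients of $\mathfrak M$ are $\mathcal S_m\sum_\be m_\be e^{-im\vartheta_\be}$. By the Vandermonde determinant, the last sum cannot vanish for five consecutive values of $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split} for $s\geq\sqrt2$]
Fix $\eta$ as in Lemma \ref{nonzero}. We show that $(a-b)/G(\ell)\to\mathfrak M(\theta_\eta)$. In the ball $r_i\leq\ell/4$, estimates \eqref{tail} and \eqref{elem} give
\begin{equation}\label{local}
|E|\leq Ce^{-sr_i}\sum_{j\neq i}G(r_j),\qquad G(r_j)\leq CG(y_j-y_i)\,e^{(y-y_i)\cdot\be_{ij}}.
\end{equation}
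Outside these balls, \eqref{E} gives $|E|\leq e^{-(1+\gamma)\ell}$, because $s>1$. Hence $\|E\|_\infty+\|\phi\|_\infty\leq CG(\ell)$.

Let $i\in\{P,R\}$. With sums over the three edges at $i$, we have locally uniformly
$$
\frac{E(y_i+y)}{G(\ell)}\to\tau_i\sum w_eF'(W)\kappa\,e^{y\cdot\be},\qquad
\frac{\phi(y_i+y)}{G(\ell)}\to\tau_i\sum w_e\Phi_\be.
$$
The first limit follows from \eqref{tail} and Lemma \ref{discrete}. The second is obtained by passing to the limit in $(-\Delta+1-\cB)\phi=E$ and in the orthogonality conditions, and then using Lemma \ref{ground}.

It remains to justify the passage to the limit in \eqref{ab}. Where $r_i=d_1$, we have $|\cB\phi|e^{y\cdot\theta}\leq CG(\ell)e^{y_i\cdot\theta-\gamma r_i}$. Together with \eqref{height}, this takes care of $\cB\phi$. For $E$ we use
\begin{equation}\label{tangent}
y\cdot\theta-s|y|-|y-\be|\leq-1-(s-|\theta+\be|)|y|.
\end{equation}
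It shows that $\Upsilon(\theta,\be)\leq-1$ whenever $\be\cdot\theta\leq0$. By \eqref{pair}, \eqref{height} and Lemma \ref{discrete}, we get $\int H_{ij}e^{y\cdot\theta}\leq e^{-(1+\gamma)\ell}$ for all pairs, except the six with $i\in\{P,R\}$ and $j\sim i$.

For those six, $|\theta+\be_{ij}|\leq s-\gamma$ and $\be_{ij}\cdot\theta\leq-\gamma$. Then \eqref{tangent} and reflection in the bisecting hyperplane give $H_{ij}e^{y\cdot\theta}\leq Ce^{-\ell-\gamma r_i}$ in $\R^n$. Thus only the balls $r_P\leq\ell/4$ and $r_R\leq\ell/4$ contribute to the limit. There, \eqref{local} bounds the contribution of these pairs to $|E|e^{y\cdot\theta}$ by $CG(\ell)e^{-\gamma r_i}$. Dominated convergence completes the proof.
\end{proof}

\subsection{The case $s<\sqrt2$}
If $\be\cdot\theta=0$, then $\Upsilon(\theta,\be)=-\upsilon$ for a constant $\upsilon\in(0,1)$. Indeed, the function being maximized is negative on the admissible set. It equals $-1$ at the origin, and it increases from there in the direction $\theta+\be$.

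If $\be\cdot\theta<0$, then $\Upsilon(\theta,\be)<-\upsilon$. To see this, take $\be=(1,0)$ and an admissible point $y=(y^1,y^2)\neq0$. Replace $\theta$ by $(0,1)$. Replace $y$ by $(y^1,|y^2|)$ if $y^1\geq0$, and by $(0,|y|)$ otherwise. The new point is admissible, and the value has strictly increased.

By continuity, we can therefore fix $\eta>0$ so small that
\begin{equation}\label{eta}
\Upsilon(\theta_\eta,\be_*)>\max\bigl\{-1,\ -1.03\,\upsilon,\ \Upsilon(\theta_\eta,\be)\bigr\}
\end{equation}
for the four directions $\be\neq\be_*$ in \eqref{dirs}.

\begin{proof}[Proof of Proposition \ref{split} for $s<\sqrt2$]
Let $Q$ be the point next to $P$ on the edge $PA$, and put $J=\sup H_{PQ}e^{y\cdot\theta}$. Then $\log J=\ell\,\Upsilon(\theta_\eta,\be_*)+o(\ell)$. In particular, $J\geq e^{-(1-4\gamma_1)\ell}$ for some $\gamma_1>0$ independent of $\delta$.

\textit{Step 1: the other pairs.} For $\{i,j\}\neq\{P,Q\}$ we claim that
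\begin{equation}\label{others}
\sup H_{ij}e^{y\cdot\theta}\leq e^{-\gamma\ell}J.
\end{equation}
We apply \eqref{pair}. For nonconsecutive pairs, and for consecutive pairs on the five edges at $P$ and $R$ other than $PA$, the claim follows from \eqref{eta}. For the remaining consecutive pairs on $PA$, it follows from \eqref{height}. On all other edges, $y_i\cdot\theta\leq-\gamma\ell^2$.

\textit{Step 2: the main term.} Write $V_i=V(\cdot-y_i)$, and recall that $\tau_P=-1$ and $\tau_Q=1$. By \eqref{elem} and \eqref{others}, the first component of $E=(E_1,E_2)$ satisfies
$$
\int E_1e^{y\cdot\theta}=\int E_*e^{y\cdot\theta}+O(e^{-\gamma\ell}J),\qquad E_*=g(V_P)-g(V_Q)-g(V_P-V_Q).
$$
The function $E_*$ is odd under the reflection $y\mapsto\bar y$ that exchanges $y_P$ and $y_Q$. Hence
$$
\int E_*e^{y\cdot\theta}=\int_{\{r_P<r_Q\}}E_*\bigl(e^{y\cdot\theta}-e^{\bar y\cdot\theta}\bigr).
$$
Both factors on the right are nonnegative.

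The supremum $J$ is attained at a point with $r_P\leq r_Q\leq C\ell$. Within distance $3$ of this point, choose a unit ball in $\{r_P<r_Q\}$ at distance at least $1$ from the bisecting hyperplane. On this ball $r_Q-r_P\geq c$, so $V_Q\leq(1-c)V_P$ and $E_*\geq cV_P^sV_Q\geq\ell^{-C}H_{PQ}$. Also $e^{\bar y\cdot\theta}\leq(1-c)e^{y\cdot\theta}$ there. We conclude that $\int E_1e^{y\cdot\theta}\geq\ell^{-C}J$.

\textit{Step 3: the remaining terms.} By \eqref{E} and \eqref{others}, we have $|E|\leq\ell^C\omega_0$, where $\omega_0=\min\{Je^{-y\cdot\theta},e^{-d_2}\}\leq1$. In the same way, $|E_2|\leq\ell^Ce^{-(p-q)d_1}\omega_0$. The weight $\omega_0^{1-\delta}$ is admissible, so $|\phi|\leq\ell^C\omega_0^{1-\delta}$.

Now $y\cdot\theta\leq d_1+1$ and $d_2\geq\ell-d_1-C$. For small $\delta$ and $\gamma_2=\frac12\min\{s,p-q\}$, it follows that
$$
(|E_2|+|\cB\phi|)\,e^{y\cdot\theta}\leq\ell^Ce^{-\gamma_2d_1}\min\{J,e^{2d_1-\ell}\}^{1-\delta}.
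$$
Where $d_1\leq\gamma_1\ell$, the minimum is at most $e^{-2\gamma_1\ell}J$. Elsewhere, the factor $e^{-\gamma_2d_1}$ is at most $e^{-\gamma_1\gamma_2\ell}$. Since $J^{-\delta}\leq e^{\delta\ell}$, the integral is $O(e^{-\gamma\ell}J)$, provided $\delta$ was chosen small in terms of $\gamma_1$ and $\gamma_2$. By \eqref{ab}, $a-b\geq\ell^{-C}J\geq e^{-2\ell}$.
\end{proof}

\section{The half-space problem}\label{s5}

\subsection{A perturbation lemma}
We keep $z$ fixed and perturb the Green operator. Let $\cX$ be the space of pairs $h$ on $\R^n$ with $\|h\|_\cX=\|e^{\sigma|y|/2}h\|_\infty<\infty$. The operator $T_0h=G*h$ is bounded on $\cX$. For a bounded linear operator $T$ on $\cX$, define a $C^1$ map of $\cX\times\R^3$ into itself by
$$
\cF_T(h,c)=\Bigl(h-F(Th)-\sum_{\mu\in\cI}c_\mu Z_\mu,\ \bigl(\langle Th-z,Z_\mu\rangle\bigr)_{\mu\in\cI}\Bigr).
$$

\begin{lemma}\label{perturb}
Let $C_0$ be given and let $\ell$ be large. Suppose that
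\begin{equation}\label{T}
\|T\|_{\cX\to\cX}\leq C_0,\qquad\|T-T_0\|_{\cX\to L^\infty}\leq e^{-\ell^4}.
\end{equation}
Then $\cF_T$ has exactly one zero $(h_T,c_T)$ in the closed ball of radius $e^{-\ell^3}$ about $(F(z),0)$. For every $(h,c)$ in this ball,
\begin{equation}\label{apost}
\|(h,c)-(h_T,c_T)\|\leq e^{C\ell^2}\|\cF_T(h,c)\|.
\end{equation}
If the operators $T_j$ satisfy \eqref{T} and $T_jh_T\to Th_T$ uniformly, then $(h_{T_j},c_{T_j})\to(h_T,c_T)$.
\end{lemma}
\begin{proof}
We have $\cF_{T_0}(F(z),0)=0$. Let $\mathcal L$ be the derivative at this point. The $\cX$-norms of $F(z)$, $F'(z)$ and $Z_\mu$ are at most $e^{C\ell^2}$. Applying Proposition \ref{entire}(ii) to $T_0h$, after subtracting a combination of the $Z_\mu$, we get $\|\mathcal L^{-1}\|\leq e^{C\ell^2}$. On the ball, the H\"older continuity of $F'$ gives $\|\cF_T'-\mathcal L\|\leq e^{C\ell^2-\sigma\ell^3}$. For uniformly bounded $z_1,z_2\in\cX$, we also have
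\begin{equation}\label{interp}
\|F(z_1)-F(z_2)\|_\cX\leq C(\|z_1\|_\cX+\|z_2\|_\cX)\|z_1-z_2\|_\infty^\sigma.
\end{equation}
Hence $\|\cF_T(F(z),0)\|\leq e^{C\ell^2-\sigma\ell^4}$. So $\mathrm{Id}-\mathcal L^{-1}\cF_T$ maps the ball into itself with Lipschitz constant at most $1/2$. This gives the zero and \eqref{apost}. The last assertion follows from \eqref{apost} and \eqref{interp}.
\end{proof}

\subsection{The force exerted by the boundary}
Put $\lambda=|t_a-t_b|/2$ and $\bar t=(t_a+t_b)/2$. By \eqref{zeros} and Proposition \ref{split}, $0<\lambda\leq e^{-\gamma\ell}$. We consider the half-spaces $\Pi=\{y\cdot\theta(t)<d\}$ with
\begin{equation}\label{box}
\tfrac14\lambda^{-2}\leq d\leq\lambda^{-2},\qquad|t-\bar t|\leq\tfrac12\lambda.
\end{equation}
Note that $d$ is larger than every power of $\ell$. Let $T_\Pi h$ be the bounded solution of $(-\Delta+1)\psi=h$ in $\Pi$ with zero boundary values, extended by zero. By the maximum principle, $|T_\Pi h|\leq G*|h|$ and $\|T_\Pi-T_0\|_{\cX\to L^\infty}\leq Ce^{-\sigma d/2}$. Thus Lemma \ref{perturb} gives a pair $\hat z=(\hat u,\hat v)=T_\Pi h_{T_\Pi}$, continuous in $(d,t)$, such that
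\begin{equation}\label{hatz}
S(\hat z)=\sum_{\mu\in\cI}c_\mu Z_\mu\quad\text{in }\Pi,\qquad\hat z=0\quad\text{on }\partial\Pi.
\end{equation}

Write the points of $\partial\Pi$ as $y=d\theta(t)+\sqrt d\,\xi$ with $\xi\perp\theta(t)$, and let $\xi_1=\xi\cdot\theta'(t)$. Define
$$
\cP_0=\int_{\partial\Pi}\partial_\nu\hat u\,\partial_\nu\hat v,\qquad
\cP_1=\int_{\partial\Pi}\xi_1\,\partial_\nu\hat u\,\partial_\nu\hat v,\qquad\cP_2=0.
$$
Let $X_0=\theta(t)$ and $X_2=\theta'(t)$. Let $X_1$ be the rotation field of $\R^2$ about $d\theta(t)$, normalized by $X_1\cdot\nu=\xi_1$ on $\partial\Pi$. Pairing \eqref{hatz} with $X_j\cdot\nabla\hat z$ and integrating by parts, we find
\begin{equation}\label{noether}
\sum_{\mu\in\cI}c_\mu\langle Z_\mu,X_j\cdot\nabla\hat z\rangle=-\cP_j,\qquad j=0,1,2.
\end{equation}
The matrix of this system is invertible. Indeed, $\|\hat z-z\|_\infty\leq Ce^{-\ell^3}$, so an integration by parts shows that \eqref{killing} also holds for $\hat z$. The fields $X_j$ span the same space as the three fields used there.

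\begin{lemma}\label{force}
Let $\mathcal C=4\alpha\beta D^2G(d)^2(\pi d)^{(n-1)/2}$. Uniformly on \eqref{box},
$$
\frac{\cP_0}{\mathcal C}=(t-\bar t)^2-\lambda^2+\frac1{2d}+o(\lambda^2),\qquad
\frac{\cP_1}{\mathcal C}=\frac{t-\bar t}{\sqrt d}+o(\lambda^2).
$$
\end{lemma}
\begin{proof}
\textit{Step 1: reflection.} Let $\bar y$ be the reflection of $y$ in $\partial\Pi$, and put $\bar z(y)=z(\bar y)$. In $\Pi$ we have
$$
T_\Pi F(z)=z-\bar z+T_\Pi F(\bar z),\qquad|\bar y|\geq\max\{|y|,2d-|y|\}.
$$
By \eqref{source}, it follows that in $\Pi$
$$
|F(z-\bar z)-F(z)|+|F(\bar z)|\leq e^{C\ell^2-\sigma|y|-|\bar y|}\leq e^{C\ell^2-(1+\sigma/2)d-\sigma|y|/2}.
$$
The last bound also holds for $|\bar z||Z_\mu|$ in $\Pi$, and for $|F(z)|+|z||Z_\mu|$ outside $\Pi$. Hence $\|\cF_{T_\Pi}(F(z),0)\|\leq e^{C\ell^2-(1+\sigma/2)d}$. From \eqref{apost} and boundary gradient estimates, we obtain
\begin{equation}\label{reflect}
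\partial_\nu\hat z=2\partial_\nu z+O\bigl(e^{-(1+\sigma/3)d-\sigma|y|/2}\bigr)\quad\text{on }\partial\Pi.
\end{equation}
The error contributes $O(e^{-(2+\gamma)d})=o(\mathcal C\lambda^2)$ to $\cP_0$ and $\cP_1$.

\textit{Step 2: the far field.} Let $y=r\vartheta$, where $r\geq d$ and $|\vartheta|=1$. For $|y'|\leq r^{1/3}$,
$$
\nabla G(y-y')=-G(r)e^{y'\cdot\vartheta}\bigl[\vartheta+O\bigl((1+|y'|^2)/r\bigr)\bigr].
$$
By \eqref{source}, the region $|y'|\geq r^{1/3}$ contributes $O(e^{-r-\gamma r^{1/3}})$ to $\nabla u=\nabla G*g(v)$. Put $K(\vartheta)=\ell^C\exp(C\ell^2|\vartheta-\theta_*|)$. Since $\max_iy_i\cdot\vartheta\leq C\ell^2|\vartheta-\theta_*|$, we get
$$
\nabla u(y)=-\alpha G(r)\bigl[a(\vartheta)\vartheta+O(K(\vartheta)/r)\bigr].
$$
For the same reason, the derivatives of $a$ up to order two are $O(K(\vartheta))$. By symmetry, the spherical gradient of $a$ at $\theta(t_a)$ lies in $\R^2$.

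On $\partial\Pi$ we have $\vartheta=\theta(t)+\xi/\sqrt d+O(|\xi|^2/d)$, and $K(\vartheta)\leq\ell^Ce^{o(1)|\xi|}$. Recall that $d^{-1/2}\asymp\lambda$ and $\ell^C\lambda\to0$. Taylor's formula and \eqref{zeros} give
$$
\partial_\nu u=-\alpha DG(r)\Bigl[t-t_a+\frac{\xi_1}{\sqrt d}+o(\lambda)(1+|\xi|)^3e^{o(1)|\xi|}\Bigr].
$$
The same formula holds for $\partial_\nu v$, with $\beta$ and $t_b$ in place of $\alpha$ and $t_a$. The product of the leading terms in the two brackets is
$$
\Bigl(t-\bar t+\frac{\xi_1}{\sqrt d}\Bigr)^2-\lambda^2.
$$
Finally, $G(r)^2/G(d)^2$ tends to $e^{-|\xi|^2}$ and is bounded by $Ce^{-c|\xi|}$. We integrate in $\xi$, using \eqref{reflect} and dominated convergence, and obtain both formulas.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}]
Let $p\neq q$ and let $M$ be large. By Lemma \ref{force}, on the sides of the rectangle \eqref{box} we have
\begin{equation}\label{signs}
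\cP_0>0\ \text{ if }d=\tfrac14\lambda^{-2},\qquad
\cP_0<0\ \text{ if }d=\lambda^{-2},\qquad
\pm\cP_1>0\ \text{ if }t=\bar t\pm\tfrac12\lambda.
\end{equation}
The Poincar\'e--Miranda theorem gives a point $(d,t)$ where $\cP_0=\cP_1=0$. By \eqref{noether}, all $c_\mu$ vanish there. After a rigid motion, $\hat z$ is an exponentially decaying classical solution of \eqref{H}. Its energy is $(1-1/p-1/q)\int|\hat u|^p\asymp\ell$, which tends to infinity with $M$.

If $p=q$, we test the difference of the two equations with $u-v$. Since $f$ is increasing, we get $u=v$. The theorem of Esteban and Lions \cite{EL} states that $-\Delta u+u=|u|^{p-2}u$ has only the zero solution in $H_0^1(\R^n_+)\cap L^\infty(\R^n_+)$.
\end{proof}

\section{Concentration on spheres}\label{s6}

We now fix a large $M$ and let $\varepsilon\to0$. Unless stated otherwise, constants may depend on $M$.

\subsection{The reduced domain}
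Functions on $\Omega$ that are invariant under $O(k+1)$ depend only on $(\rho,x_{k+2},x'')\in\R^n$, where $\rho=|x'|$. Let $\mathcal D\subset\{\rho>0\}$ be the corresponding domain. By symmetry, at points of $\partial\mathcal D\cap\R^2$ with $\rho>0$, the normal lies in $\R^2$. So the nonempty bounded set $\mathcal D\cap\R^2$ has a smooth boundary in $\{\rho>0\}$.

Start at a point of this boundary where $\rho$ is largest, and follow the boundary in both directions until $\rho$ begins to decrease. This gives an arc $\Gamma:[\tau_-,\tau_+]\to\partial\mathcal D\cap\R^2$, parametrized by arclength, whose first coordinate $\rho(\tau)$ satisfies
\begin{equation}\label{arc}
\rho(\tau)>0,\qquad\rho'(\tau_-)>0>\rho'(\tau_+).
\end{equation}

For $(d,t)$ as in \eqref{box} and $\tau\in[\tau_-,\tau_+]$, put
$$
\Theta(y)=\Gamma(\tau)+\varepsilon\,\mathcal O\bigl(y-d\theta(t)\bigr).
$$
Here $\mathcal O$ is the rotation of $\R^2$ that takes $\theta(t)$ to the outer normal at $\Gamma(\tau)$, and it fixes the other variables. Then $\Theta^{-1}(\mathcal D)$ converges smoothly to $\Pi$ on bounded sets.

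Given $h\in\cX$, regard $h\circ\Theta^{-1}$ as an invariant function on $\Omega$. Solve $(-\varepsilon^2\Delta+1)\psi=h\circ\Theta^{-1}$ in $\Omega$ with zero boundary values, and extend $\psi$ by zero. View $\psi$ as a function on $\R^n$ that is even in $\rho$, and multiply it by $\min\{1,(1+\rho/\varepsilon)_+\}$. This last operation has no effect in $\{\rho\geq0\}$. We denote the composition of the result with $\Theta$ by $T_\varepsilon h$.

\begin{lemma}\label{Teps}
For small $\varepsilon$,
$$
|T_\varepsilon h|+|\nabla T_\varepsilon h|\leq C_0\|h\|_\cX\,e^{-\sigma|y|/2},
$$
with $C_0$ independent of $\varepsilon$ and $M$. Moreover, $\|T_\varepsilon-T_\Pi\|_{\cX\to L^\infty}\to0$ uniformly in $(d,t,\tau)$.
\end{lemma}
\begin{proof}
For a large constant $A$ depending only on $N$, define on $\R^N$
$$
\tilde\rho=(|x'|^2+A^2\varepsilon^2)^{1/2},\qquad
\varphi=\bigl(A^2+\varepsilon^{-2}|(\tilde\rho,x_{k+2},x'')-\Theta(0)|^2\bigr)^{1/2}.
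$$
The function $\varphi$ is smooth and differs from $|y|$ by at most $2A$. It satisfies $\varepsilon|\nabla\varphi|\leq1$ and $\varepsilon^2|\Delta\varphi|\leq C_N/A$. Hence $(-\varepsilon^2\Delta+1)e^{-\sigma\varphi/2}\geq\frac12e^{-\sigma\varphi/2}$. The maximum principle and local elliptic estimates in $\Omega/\varepsilon$ give the first assertion.

For the second, take $\varepsilon_j\to0$, convergent parameters, and a bounded sequence $h_j\in\cX$ with a weak-$*$ limit $h$. The functions $T_{\varepsilon_j}h_j$ and $T_{\Pi_j}h_j$ are uniformly Lipschitz and decay uniformly. In the variable $y$, the first order term of the reduced operator is $O(\varepsilon)$ on bounded sets. Both sequences therefore converge uniformly to the unique bounded Dirichlet solution with datum $h$ in the limiting half-space.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
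\textit{Step 1: the projected problem.} By Lemma \ref{Teps}, the operator $T_\varepsilon$ satisfies \eqref{T} for small $\varepsilon$. For fixed $h$, the function $T_\varepsilon h$ depends continuously on $(d,t,\tau)$ in the uniform norm. Lemma \ref{perturb} thus gives $z_\varepsilon=(u_\varepsilon,v_\varepsilon)=T_\varepsilon h_{T_\varepsilon}$ and $c^\varepsilon$, continuous in these parameters, with
\begin{equation}\label{proj}
-\frac1{m_\varepsilon}\operatorname{div}(m_\varepsilon\nabla z_\varepsilon)+z_\varepsilon-F(z_\varepsilon)=\sum_{\mu\in\cI}c^\varepsilon_\mu Z_\mu\quad\text{in }\Theta^{-1}(\mathcal D).
\end{equation}
Here $m_\varepsilon=(\rho\circ\Theta)^k/\rho(\tau)^k$. As $\varepsilon\to0$, uniformly in the parameters, $c^\varepsilon$ converges to the vector $c$ in \eqref{hatz}. Likewise, $z_\varepsilon$ converges to $\hat z$ uniformly and in $C^1_{\rm loc}(\Pi)$. In addition, $|z_\varepsilon|+|\nabla z_\varepsilon|\leq Ce^{-\sigma|y|/2}$.

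\textit{Step 2: three equations.} Choose a smooth vector field $Y_\tau$, supported near $\Gamma(\tau)$ and continuous in $\tau$, with the following properties. It is tangent to $\partial\mathcal D$, it equals $\Gamma'(\tau)$ at $\Gamma(\tau)$, and its derivative at that point is antisymmetric. To obtain it, write $\partial\mathcal D$ as a graph $\zeta_n=\varphi(\zeta_1,\dots,\zeta_{n-1})$ over its tangent plane, with $\partial_1=\Gamma'(\tau)$, and cut off the field
$$
\partial_1+(\partial_1\varphi)\,\partial_n-(\zeta_n-\varphi)\sum_{j<n}\partial_{1j}\varphi(0)\,\partial_j .
$$
Put $X_0^\varepsilon=X_0$, $X_1^\varepsilon=X_1$ and $X_2^\varepsilon=\mathcal O^{-1}Y_\tau\circ\Theta$. With integrals over $\Theta^{-1}(\mathcal D)$, define
$$
\mathcal R_j=\sum_{\mu\in\cI}c_\mu^\varepsilon\,\langle m_\varepsilon Z_\mu,X_j^\varepsilon\cdot\nabla z_\varepsilon\rangle,\qquad j=0,1,2.
$$
Since $X_2^\varepsilon\to\pm X_2$, the matrix in this formula converges to that of \eqref{noether}, up to the sign of one row. So $c^\varepsilon=0$ as soon as all $\mathcal R_j$ vanish. Moreover, $\mathcal R_0\to-\cP_0$ and $\mathcal R_1\to-\cP_1$ uniformly.

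To compute $\mathcal R_2$, let $\mathfrak e(z)=\nabla u\cdot\nabla v+uv-|u|^p/p-|v|^q/q$. Pair \eqref{proj} with $m_\varepsilon X_2^\varepsilon\cdot\nabla z_\varepsilon$. There is no boundary term, because the field is tangent to the boundary. We get
$$
\mathcal R_2=\int m_\varepsilon\,\nabla u_\varepsilon\cdot\bigl(DX_2^\varepsilon+(DX_2^\varepsilon)^{T}\bigr)\nabla v_\varepsilon-\int\operatorname{div}(m_\varepsilon X_2^\varepsilon)\,\mathfrak e(z_\varepsilon).
$$
The symmetric part of $DX_2^\varepsilon$ is $O(\varepsilon^2(1+|y|))$. Up to an error of the same size, $X_2^\varepsilon\cdot\nabla m_\varepsilon$ equals $\varepsilon k\rho'(\tau)/\rho(\tau)$. Consequently
\begin{equation}\label{R2}
\frac{\mathcal R_2}\varepsilon\longrightarrow-k\,\frac{\rho'(\tau)}{\rho(\tau)}\int_\Pi\mathfrak e(\hat z)
\end{equation}
uniformly. The last integral is positive for large $M$, since pairing \eqref{hatz} with $\hat z$ gives
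$$
\int_\Pi\mathfrak e(\hat z)=\Bigl(\frac12-\frac1p\Bigr)\int|\hat u|^p+\Bigl(\frac12-\frac1q\Bigr)\int|\hat v|^q+O(e^{-\ell^3}).
$$

\textit{Step 3: conclusion.} Let $\varepsilon$ be small. By \eqref{signs}, \eqref{arc} and \eqref{R2}, the functions $\mathcal R_0$, $\mathcal R_1$ and $\mathcal R_2$ have opposite signs on the opposite faces of the parameter box in the directions $d$, $t$ and $\tau$, respectively. The Poincar\'e--Miranda theorem gives a common zero $(d_\varepsilon,t_\varepsilon,\tau_\varepsilon)$, and there $c^\varepsilon=0$. By the definition of $T_\varepsilon$, the pair $z_\varepsilon\circ\Theta^{-1}$ is a bounded weak solution of \eqref{P} in the whole of $\Omega$. It is classical by elliptic regularity.

Let $\Gamma_\varepsilon\subset\partial\Omega$ be the $O(k+1)$-orbit represented by $\Gamma(\tau_\varepsilon)$. The decay of $z_\varepsilon$ gives \eqref{decay}. The values of $z_\varepsilon$ at $y_R$ and $y_P$ are close to $W(0)$ and $-W(0)$, so both components change sign as stated. By \eqref{R2}, $\rho'(\tau_\varepsilon)\to0$. For a ball or an annulus, this means that $\Gamma_\varepsilon$ tends to the great sphere $\{x_{k+2}=0,\ x''=0\}$ of the outer boundary.

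Finally, for small $\varepsilon$ the energy $(1-1/p-1/q)\int_\Omega|u|^p$ of this solution lies between $c\,\varepsilon^nM$ and $C\varepsilon^nM$, with $c$ and $C$ independent of $M$. Taking $j$ sufficiently separated values of $M$, we obtain $j$ solutions with distinct energies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ball}]
If $p\neq q$, apply Theorem \ref{main} with $k=N-2$. If $p=q$, then $u=v$ as in the proof of Theorem \ref{half}. Under \eqref{super}, the left-hand side of \eqref{poho} is then at most $-2\int_\Omega u^2$, while the right-hand side is nonnegative. Hence $u=v=0$.
\end{proof}

\end{document}
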